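\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{remark}[subsubsection]{Remark}
\newenvironment{proof}{\noindent{\bf Proof}:\quad}{\hfill$\Box$\par\medskip}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\FF}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Nm}{{\rm Nm}\,}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Ker}{{\rm Ker}\,}
\newcommand{\Coker}{{\rm Coker}\,}
\newcommand{\Hom}{{\rm Hom}}
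\newcommand{\ord}{{\rm ord}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\odd}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Class numbers modulo four in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a prime $p\equiv 3 \pmod 4$ the factorial $((p-1)/2)!$ is $\pm1$ modulo
$p$, and the problem of deciding the sign goes back to Dirichlet. We show,
unconditionally, that this sign, and hence the class number of
$\QQ(\sqrt{-p})$ modulo $4$, can be computed in expected time polynomial in
$\log p$.

Assuming a zero-free half-plane for quadratic Hecke $L$-functions, we then
compute in expected polynomial time the odd part modulo $4$ of the class number
of any imaginary quadratic field whose discriminant is given in factored form.
\end{abstract}

\section*{}

By Wilson's theorem the square of $((p-1)/2)!$ is $(-1)^{(p+1)/2}$ modulo an odd
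prime $p$. For $p\equiv3\pmod4$ this half factorial is therefore a sign, and in
1828 Dirichlet \cite{Dir} raised the question of determining it. The classical
answer involves the class number $h(-p)$.\\

\noindent {\bf Theorem A} (see \cite{Mor}):\ Let $p>3$ be a prime with
$p\equiv3\pmod4$. Then
$$\Bigl(\frac{p-1}{2}\Bigr)!\equiv(-1)^{(h(-p)+1)/2}\pmod p.$$

Neither side is easy to evaluate for large $p$. Factorials modulo $p$ can be
computed in time $p^{1/2+o(1)}$ \cite{BGS}. One can do better on average over
all primes up to a bound \cite{CGH}, or on a quantum computer \cite{Tal}. The
class number $h(D)$ of a negative discriminant $D$ can be computed in time
$|D|^{1/2+o(1)}$, and under the generalized Riemann hypothesis (GRH) in expected
time $\exp(O(\sqrt{\log|D|\log\log|D|}))$ \cite{HM}. Williams \cite{Wil}
determined $h(-p)$ modulo $4$, but in terms of the arithmetic of $\QQ(\sqrt p)$,
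including its class number. We know of no earlier classical algorithm that finds
the sign for a given $p$ faster than by computing $h(-p)$ in full.

The power of $2$ in a class number, on the other hand, is accessible by Gauss's
theory of genera and ternary forms.\\

\noindent {\bf Theorem B} (\cite{Lag}, see also \cite{BS}):\ Given the
factorization of $D$, the $2$-Sylow subgroup of the class group of discriminant
$D$ can be computed in expected polynomial time.\\

Writing $h(D)=2^kh'$ with $h'$ odd, this gives $k$ and says nothing about $h'$.

\subsection*{The results}
In this paper we compute the next binary digit of the class number, that is,
$h'$ modulo $4$. Throughout, {\em polynomial time} refers to a classical
randomized algorithm whose output is always correct and whose expected running
time is polynomial in the length of the input.

Some of our statements use the following weak form of GRH.
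\begin{itemize}
\item[(Z)] There is $\delta\in(0,1/2]$ such that, for all number fields $F$ of
degree at most $8$, the $L$-functions of the Hecke characters of $F$ of order at
most $2$ have no zeros with ${\rm Re}\,s>1-\delta$.
\end{itemize}
Zero-free half-planes have recently been announced in \cite{OAI} for $F=\QQ$ and
in \cite{Liu} for number fields. We do not rely on these preprints, and we keep
(Z) as a hypothesis wherever it is needed.\\

\noindent {\bf Theorem A${}'$}:\ {\em Given a prime $p\ge5$ and a supersingular
elliptic curve over $\FF_p$, one can compute $((p-1)/2)!$ modulo $p$ in
polynomial time. The curve need not be given if $p\not\equiv1\pmod{12}$. If
{\rm (Z)} holds for $F=\QQ$, it need not be given for any $p$.}\\

\noindent {\bf Corollary}:\ {\em For primes $p\equiv3\pmod4$, the class number
$h(-p)$ can be computed modulo $4$ in polynomial time, unconditionally.}\\

The proof occupies Sections 1--3. Let $E\colon y^2=f(x)$ be supersingular, with
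$f$ a monic cubic, let $e$ be a root of $f$, and let $b(E)$ be the coefficient
of $x^{p-2}$ in $f^{(p-1)/2}$. In Section~1 we prove the identity
\begin{equation}\label{main}
\leg{b(E)}{p}=\Bigl(\frac{p-1}{2}\Bigr)!\; f'(e)^{(p^2-1)/8}.
\end{equation}
The element $b(E)$ is the only nonzero entry in the matrix of Verschiebung on
the de Rham cohomology of $E$. The characteristic polynomial does not see it, so
point counting does not help. We obtain it instead from a chain of isogenies of
small degree between abelian varieties of dimension $8$.

The device of placing a given isogeny inside such a chain rests on Kani's lemma
\cite{Kani} and Zarhin's trick. It was developed for the attacks on the
cryptosystem SIDH \cite{CD,MMPPW,Rob0}. Robert made it a general tool and showed
that it gives access to infinitesimal data as well, such as canonical lifts of
ordinary curves \cite{Rob1,Rob2,Rob3}. Section~2 is a self-contained version of
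his construction in the form that we need. We have made no attempt to keep the
exponent of the running time small, and it is very large.\\

For composite discriminants the odd part lies behind an arbitrarily high power
of $2$. We reach it as follows.\\

\noindent {\bf Theorem B${}'$}:\ {\em Assume {\rm (Z)}. Given a negative
discriminant $D$ and its factorization, one can compute in polynomial time the
integer $k$ and the residue of $h'$ modulo $4$, where $h(D)=2^kh'$ with $h'$
odd.}\\

The proof is in Sections 4 and 5. Take four imaginary quadratic fields whose
discriminants multiply to a square. The theorem of Dasgupta, Kakde, Silliman and
Wang \cite{DKSW} determines the Stickelberger element of their compositum, up to
a unit of a $2$-adic group ring, from a finite $2$-primary module. The norm of
such a unit is $1$ modulo $4$. Hence the module determines the product of the
four odd parts modulo $4$. We show in the Appendix that the module can be
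computed without knowing any class number or fundamental unit. A short sequence
of these relations reduces $D$ to the half factorials of its prime divisors and
of a few auxiliary primes.

By Gauss's formula, the number $r_3(n)$ of representations of $n$ as a sum of
three squares is the class number of $\QQ(\sqrt{-n})$ times a rational number
that can be read off from the factorization of $n$. We thus get:\\

\noindent {\bf Corollary}:\ {\em Assume {\rm (Z)}. Given the factorization of an
integer $n>0$ with $r_3(n)\neq0$, one can compute the odd part of $r_3(n)$
modulo $4$ in polynomial time.}

\subsection*{Open problems}
Both arguments stop at the modulus $4$. The identity \eqref{main} carries one
bit of information, and the norms of units in Section~4 need not be $1$
modulo~$8$.\\

\noindent {\bf Question C}:\ {\em Can $h(-p)$ be computed modulo $8$, or modulo
$3$, in polynomial time for primes $p\equiv3\pmod4$?}\\

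It would also be good to have a deterministic algorithm. In Theorem~A${}'$
randomness is used to factor polynomials over finite fields and to write one
integer as a sum of four squares. Finally, we prove nothing about the
distribution of Dirichlet's sign as $p$ varies.

\subsection*{Notation}
For a negative fundamental discriminant $D$ we let $\chi_D$ be the associated
primitive character. Thus $L(0,\chi_D)=2h(D)/w$, where $w$ is the number of
roots of unity in $\QQ(\sqrt D)$. For $a=2^ku\in\QQ_2^*$ with $u\in\ZZ_2^*$ we
define $\odd{a}\in\{\pm1\}$ by $\odd{a}\equiv u\pmod 4$. This is multiplicative
in $a$. Norms are written ${\rm Nm}$.

We use freely the standard polynomial time algorithms for finite fields, for
linear algebra over $\ZZ$, and for elements and ideals of a number field of
bounded degree whose ramified primes are known; see \cite{Coh,Len}.

\section{Half factorials and supersingular curves}
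In Sections 1--3 we let $p\ge5$ be a prime, $m=(p-1)/2$, and
$$E\colon\ y^2=f(x)=x^3+a_4x+a_6$$
a supersingular elliptic curve over $\FF_p$ with origin $O$. Let
$\omega=dx/2y$, and let $\partial=2y\,d/dx$ be the dual invariant derivation.
Since $\#E(\FF_p)=p+1$ is even, $f$ has a root $e\in\FF_p$.

\subsection{The invariant $b(E)$}
Recall that $b(E)$ is the coefficient of $x^{p-2}$ in $f^m$. It has two other
descriptions.

\begin{lemma}\label{twodesc} We have
$$b(E)=-\sum_{P\in E(\FF_p),\ P\ne O}x(P)\qquad\hbox{and}\qquad
b(E)=-\partial^{p-1}x.$$
\end{lemma}
\begin{proof}
The sum of the abscissae equals $\sum_{x\in\FF_p}x(1+f(x)^m)$. For $j>0$ the
power sum $\sum_{x\in\FF_p}x^j$ is $-1$ if $p-1$ divides $j$, and $0$ otherwise.
As $\deg(xf^m)=3m+1<2(p-1)$, the first formula follows.

Write $\omega=f^m\,dx/2y^p$. The coefficient of $x^{p-1}$ in $f^m$ vanishes
because $E$ is supersingular. Hence the Cartier operator $C$ satisfies
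$C(\omega)=0$ and $C(x\omega)=b(E)\omega$. In particular $\omega=dt$ for a
rational function $t$, and $\partial=d/dt$. Write $x=\sum_{j=0}^{p-1}c_j^pt^j$
with $c_j\in\FF_p(E)$. Then $C(x\,dt)=c_{p-1}dt$, so $c_{p-1}=b(E)$ and
$\partial^{p-1}x=(p-1)!\,b(E)^p=-b(E)$.
\end{proof}

\subsection{A Hankel determinant}
We evaluate one determinant in two ways. The first evaluation is a form of the
Stieltjes--Rogers continued fraction for ${\rm sn}^2$ \cite{Rog}. The second
uses supersingularity.

\begin{proposition}\label{identity} In $\FF_p$ we have
$b(E)^m=m!\,f'(e)^{m(m+1)/2}$. That is, \eqref{main} holds.
\end{proposition}
\begin{proof}
Put $u=x-e$, so that $f=u^3+3eu^2+f'(e)u$. The operator
$\Lambda=\partial^2=4f\,d^2/du^2+2f'\,d/du$ acts on $\FF_p[u]$ by
$$\Lambda u^j=2j(2j+1)\,u^{j+1}+12ej^2\,u^j+2j(2j-1)f'(e)\,u^{j-1}.$$
Let $\mu_n$ be the value of $\Lambda^nu$ at $u=0$, and let
$\Delta=\det(\mu_{i+j-1})_{1\le i,j\le m}$.

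Write $\Lambda^{j-1}u=\sum_kc_{kj}u^k$, and let $d_{ik}$ be the value of
$\Lambda^iu^k$ at $u=0$. For $i\ge1$ we have $d_{i0}=0$, so
$\mu_{i+j-1}=\sum_{k\ge1}d_{ik}c_{kj}$. The formula for $\Lambda$ shows that
$c_{kj}=0$ for $k>j$ and $d_{ik}=0$ for $k>i$, and that
$$c_{jj}=(2j-1)!,\qquad d_{ii}=(2i)!\,f'(e)^i.$$
Therefore $\Delta=1!\,2!\cdots(p-1)!\;f'(e)^{m(m+1)/2}$. Since
$k!\,(p-1-k)!=(-1)^{k+1}$ in $\FF_p$, pairing off the factorials gives
$$\Delta=(-1)^{m(m+1)/2}\,m!\,f'(e)^{m(m+1)/2}.$$

By Lemma~\ref{twodesc}, $\Lambda^mu$ is the constant $-b(E)$. So $\mu_m=-b(E)$
and $\mu_n=0$ for $n>m$. The matrix $(\mu_{i+j-1})$ thus vanishes below its
antidiagonal, and
$$\Delta=(-1)^{m(m-1)/2}(-b(E))^m=(-1)^{m(m+1)/2}\,b(E)^m.$$
\end{proof}

\begin{remark}{\rm For $p\equiv3\pmod4$ take $f=x^3+x$ and $e=0$. With
Theorem~A we find that $h(-p)$ is congruent modulo $4$ to the Legendre symbol of
the sum of the abscissae of the affine points of $E(\FF_p)$. For $p=7$ this sum
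is $4$, a square, and $h(-7)=1$. For $p=23$ it is $-\binom{11}{5}=-2$, a
nonsquare, and $h(-23)=3$.}
\end{remark}

\section{Factoring an endomorphism of $E^8$}
The group $E(\FF_p)$ is the kernel of $\alpha=1-\pi$, where $\pi$ is Frobenius.
The isogeny $\alpha$ has degree $p+1$, its dual is $\hat\alpha=1+\pi$, and
$\alpha^*\omega=\omega$.

\subsection{The chain}\label{chain}
Let $\ell_1<\ell_2<\cdots$ be the odd primes other than $p$, and let $r$ be
minimal with $N=\ell_1\cdots\ell_r>p+1$. Then $r$, $\ell_r$ and $\log N$ are
$O(\log p)$. By Rabin and Shallit \cite{RS} we can find, unconditionally and in
polynomial time, integers with
$$N-p-1=q_1^2+q_2^2+q_3^2+q_4^2.$$
Quaternion multiplication gives an integer $4\times4$ matrix $Q$ with first row
$(q_1,\dots,q_4)$ and $QQ^t=Q^tQ=(N-p-1)I_4$. Let $X=E^8$, with the product
polarization $\lambda$, and put
$$\Phi=\begin{pmatrix}\alpha I_4&Q\\-Q^t&\hat\alpha I_4\end{pmatrix}\in
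{\rm End}(X).$$
Multiplying by the conjugate transpose gives $\Phi^\vee\lambda\Phi=N\lambda$. So
$\Ker\Phi$ is a maximal isotropic subgroup of $X[N]$. It is the direct sum of
maximal isotropic subgroups $\Gamma_i\subset X[\ell_i]$.

Put $X_i=X/(\Gamma_1+\dots+\Gamma_i)$, and let
$\varphi_i\colon X_{i-1}\to X_i$ be the quotient map. The polarization
$\ell_1\cdots\ell_i\lambda$ descends to a principal polarization $\lambda_i$ of
$X_i$ \cite[\S23]{MumAV}. We identify $(X_r,\lambda_r)$ with $(X,\lambda)$ in
such a way that $\Phi=\varphi_r\cdots\varphi_1$.

Let $\cL_i=(1,\lambda_i)^*\cP_i^{\otimes2}$, where $\cP_i$ is the Poincar\'e
bundle on $X_i\times X_i^\vee$. It is symmetric and defined over $\FF_p$, and
$$\varphi_i^*\cL_i\cong\cL_{i-1}^{\otimes\ell_i},\qquad\cL_r=\cL_0.$$
Over $\overline\FF_p$ it is the fourth power of a bundle defining $\lambda_i$.
Hence it is very ample, it has $n=4^8$ independent sections, and every section
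of $\cL_i^{\otimes d}$ is a form of degree $d$ in these \cite{MumQ}.

We have $\cL_0\cong\cO(4T)$ with $T=\sum_j{\rm pr}_j^*(O)$. Let
$\iota_0\colon X\to\PP^{n-1}$ be the Segre product of the eight embeddings
$(1:x:y:x^2)$. Its first coordinate is a section $s$ of $\cL_0$ with divisor
$4T$.

\subsection{Sections and torsion points}
We handle sections through their values at torsion points. Let $\rho\ne p$ be
the least prime exceeding both $\ell_r$ and $2\cdot8!\cdot4^8$, so that
$\rho=O(\log p)$. Fix $i$ and $1\le d\le\ell_r$. Put $\cM=\cL_i^{\otimes d}$ and
$Z=X_i[\rho]$, a set of $\rho^{16}$ geometric points.

\begin{lemma}\label{zeros} A nonzero section of $\cM$ over $\overline\FF_p$
vanishes at fewer than half of the points of $Z$.
\end{lemma}
\begin{proof}
Let $Y$ be its divisor. Seven general members of $|\cL_i|$ through the origin
intersect in a curve $C$ that meets $[\rho](Y)$ in a finite set. Then
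$[\rho]^{-1}C$ contains $Z$, meets $Y$ in a finite set, and is cut out by seven
members of $|\cL_i^{\otimes\rho^2}|$. Hence
$$\#(Y\cap Z)\le d\rho^{14}(\cL_i^8)=d\rho^{14}\cdot8!\cdot4^8<\rho^{16}/2.$$
\end{proof}

Let $k$ be a finite field over which the points of $Z$ are rational.
Trivializing $\cM$ at each point of $Z$ gives an evaluation map from
$H^0(\cM)\otimes k$ to $k^Z$. It is injective by Lemma~\ref{zeros}.

\begin{lemma}\label{scale} Let $V,V'\subset k^Z$ be the images of the evaluation
maps for two choices of trivializations. The diagonal matrices carrying $V'$
into $V$ are the scalar multiples of the change of trivializations. In
particular, this change is found from $V$ and $V'$, up to a scalar, by solving a
linear system.
\end{lemma}
\begin{proof}
We may assume that the two choices agree. A diagonal matrix preserving $V$ is
diagonalizable on $V$. Eigenvectors with distinct eigenvalues would have
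disjoint supports, which Lemma~\ref{zeros} forbids. So the matrix is scalar on
$V$. Since $\cM$ has no base points, it is a scalar matrix.
\end{proof}

\subsection{Equations for the chain}

\begin{proposition}\label{forms} One can compute in polynomial time $n$-tuples
$\Psi_1,\dots,\Psi_r$ of forms in $n$ variables over $\FF_p$, with $\Psi_i$ of
degree $\ell_i$, such that the entries of $\Psi=\Psi_r\circ\dots\circ\Psi_1$
have no common zero on $\iota_0(X)$ and
$\Psi\circ\iota_0=\iota_0\circ\Phi$.
\end{proposition}
\begin{proof}
We construct inductively tuples $\Psi_i$ without common zeros on
$\iota_{i-1}(X_{i-1})$ such that
$\Psi_i\circ\iota_{i-1}=\iota_i\circ\varphi_i$, where $\iota_i$ is the embedding
of $X_i$ by some basis of $H^0(\cL_i)$.

Suppose that $\Psi_1,\dots,\Psi_{i-1}$ are known. Write $\ell=\ell_i$,
$\cM=\cL_{i-1}^{\otimes\ell}$, $Z=X_{i-1}[\rho]$ and $\Gamma=\Ker\varphi_i$. The
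field $k=\FF_p(E[\rho\ell])$ has degree at most $(\rho\ell)^4$. By factoring
division polynomials we construct $k$ and list $X[\rho\ell]$, and by evaluating
$\Phi$ we find $\Gamma_i$. The quotient map identifies $X[\rho]+\Gamma_i$ with
$Z+\Gamma$. So we know the group law on $Z+\Gamma$, and applying
$\iota_0,\Psi_1,\dots,\Psi_{i-1}$ in turn gives a vector $w(z)\in k^n$ of
homogeneous coordinates for each $z\in Z+\Gamma$. By Lemma~\ref{zeros}, the
space $W=H^0(\cM)\otimes k$ is the space of forms of degree $\ell$ modulo those
that vanish at $w(z)$ for all $z\in Z$.

Let $\tau$ be either $[-1]$ or the translation by some $\gamma\in\Gamma$. Then
$\tau^*\cM\cong\cM$. The map
$$\ev_\tau\colon W\longrightarrow k^Z,\qquad
A\longmapsto\bigl(A(w(\tau z))\bigr)_{z\in Z},$$
evaluates the section $\tau^*A$ in certain trivializations. By
Lemma~\ref{scale} we find a diagonal matrix $\beta$ carrying the image of
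$\ev_\tau$ onto that of $\ev_{\rm id}$. The operator
$\ev_{\rm id}^{-1}\circ\beta\circ\ev_\tau$ is then, up to a scalar, the
automorphism of $W$ induced by $\tau^*$ and any isomorphism
$\tau^*\cM\cong\cM$. Call it $J$ for $\tau=[-1]$, and $U_\gamma$ for the
translation by $\gamma$.

We now remove the unknown scalars. An isomorphism $\cM\cong\varphi_i^*\cL_i$
defines an action $\gamma\mapsto\widetilde U_\gamma$ of $\Gamma$ on $W$, whose
invariants are $W_0=\varphi_i^*H^0(\cL_i)\otimes k$. The operator $U_\gamma$ is
proportional to $\widetilde U_\gamma$. Since $\cL_i$ is symmetric, $J$ comes
from an isomorphism $[-1]^*\cL_i\cong\cL_i$, and so
$J\widetilde U_\gamma J^{-1}=\widetilde U_{-\gamma}$. Therefore
$$U_\gamma JU_\gamma^{-1}J^{-1}=\widetilde U_{2\gamma}.$$
As $\ell$ is odd, $W_0$ is the common fixed space of these commutators.

The inverse image of $W_0$ in the space of forms of degree $\ell$ is defined
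over $\FF_p$, so its reduced echelon basis has coefficients in $\FF_p$. We let
$\Psi_i$ consist of $n$ elements of this basis that are independent in $W$. This
completes the inductive step.

At the end, $\iota_r$ and $\iota_0$ embed $X$ by two bases of $H^0(\cL_0)$. For
$z\in X[\rho]$ we know coordinates of $\Phi z$ in both embeddings, and $\Phi$
permutes $X[\rho]$. Lemma~\ref{scale}, with $d=1$, gives the change of basis up
to a scalar. Once one of its entries is normalized to $1$ it is defined over
$\FF_p$, and we absorb it into $\Psi_r$.

The number $n$ is constant. So the numbers of points and of monomials, and the
degrees of the fields, are all $(\log p)^{O(1)}$.
\end{proof}

\section{Proof of Theorem A${}'$}

\subsection{Two summation formulas}
For a divisor $Y=\sum n_P(P)$ on $E$ whose support avoids $O$, put
$x[Y]=\sum n_P\,x(P)$.

\begin{lemma}\label{sums} {\rm (i)} If $g$ is a rational function on $E$ that is
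a unit at $O$, then
$x[{\rm div}\,g]=-\partial(\partial g/g)(O)$.\\
{\rm (ii)} For a point $P\ne O$ and an integer $q$ we have
$$x[\alpha^*(P)]=x(P)-b(E),\qquad x\bigl[[q]^*(P)\bigr]=q^2x(P).$$
\end{lemma}
\begin{proof}
For the parameter $t=-x/y$ at $O$ we have $x=t^{-2}+O(t^2)$ and
$\omega=(1+O(t^4))dt$. So the form $x\,dg/g=x\,(\partial g/g)\,\omega$ has
residue $\partial(\partial g/g)(O)$ at $O$. Part (i) is the residue theorem for
this form.

Let $\beta$ be a separable endomorphism with $\beta^*\omega=c\,\omega$. V\'elu's
formula \cite{Velu} reads
$$x[\beta^*(P)]=c^2x(P)+\sum_{P'\in\Ker\beta,\ P'\ne O}x(P').$$
For $\beta=\alpha$ we apply Lemma~\ref{twodesc}. For $\beta=[q]$ with $p\nmid q$
the last sum vanishes. Indeed it is proportional to the second coefficient of
the squared division polynomial, which is a polynomial of weight $2$ in $a_4$
and $a_6$. If $p\mid q$, all multiplicities in $[q]^*(P)$ are divisible by $p$,
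and both sides of the claimed formula are zero.
\end{proof}

\subsection{Computing $b(E)$}\label{computeb}
By Lemma~\ref{zeros} there is $z\in X[\rho]$ with $s(z)\ne0$ and
$s(\Phi z)\ne0$, and we find one by inspection. Write $z=(z_1,\dots,z_8)$ and
$\Phi z=(z_1',\dots,z_8')$. All these points differ from $O$.

The first entry of $\Psi$ restricts on $X$ to the section $\Phi^*s$ of
$\Phi^*\cL_0\cong\cL_0^{\otimes N}$. Consider the function
$$g(P)=\frac{\Phi^*s}{s^N}\bigl(z+(P,O,\dots,O)\bigr)$$
on $E$. It is a unit at $O$. The first column of $\Phi$ is
$(\alpha,0,0,0,-q_1,\dots,-q_4)$, so
$${\rm div}\,g=4\Bigl(\alpha^*(-z_1')+\sum_{j=1}^4[q_j]^*(z_{4+j}')
-N\cdot(-z_1)\Bigr),$$
where $-z_1$ and $-z_1'$ are negatives in the group $E$. Lemma~\ref{sums} gives
\begin{equation}\label{bformula}
b(E)=\frac14\,\partial\Bigl(\frac{\partial g}{g}\Bigr)(O)+x(z_1')
+\sum_{j=1}^4q_j^2\,x(z_{4+j}')-N\,x(z_1).
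\end{equation}

It remains to evaluate the first term. Let $v$ be the vector of coordinate
functions of $\iota_0$, normalized to have first entry $1$, and let $\partial$
act on it through the first factor of $X$. Let $k=\FF_p(E[\rho])$. Apply
$\Psi_1,\dots,\Psi_r$ in turn to the vector
$$v(z)+t\,(\partial v)(z)+\tfrac12t^2\,(\partial^2v)(z)$$
with entries in $k[t]/(t^3)$. This takes polynomial time. The first entry of the
result is the Taylor expansion $g_0+g_1t+g_2t^2$ of $g$ at $O$ with respect to
$\partial$, and
$$\partial(\partial g/g)(O)=2g_2/g_0-(g_1/g_0)^2.$$
Thus \eqref{bformula} computes $b(E)$ in polynomial time.

\subsection{Small primes}
Hypothesis (Z) enters the paper only through the following standard lemma.

\begin{lemma}\label{small} {\rm (i)} Assume {\rm (Z)}. Let $F$ have degree at
most $8$ and discriminant $d_F$, let $\fm$ be a nonzero integral ideal, and put
$C=3|d_F|\,\Nm\fm$. The primes not dividing $\fm$ of norm
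$O((\log C)^{1/\delta})$ generate a subgroup of odd index in the narrow ray
class group modulo $\fm$.\\
{\rm (ii)} Assume {\rm (Z)} for $F=\QQ$. For every prime $q\equiv1\pmod4$ there
is a prime $\ell\equiv3\pmod4$ with $\leg{\ell}{q}=-1$, $\ell>3$ and
$\ell=O((\log q)^{1/\delta})$.
\end{lemma}
\begin{proof}
Let $\chi$ be a character modulo $\fm$ of order at most $2$, and let $\Lambda_F$
be the von Mangoldt function. The explicit formula \cite[Ch.~5]{IK} and (Z) give
$$\sum_{\Nm\fa\le x}\chi(\fa)\Lambda_F(\fa)\Bigl(1-\frac{\Nm\fa}{x}\Bigr)
=\kappa\,\frac x2+O(x^{1-\delta}\log C)\qquad(x\ge2),$$
with $\kappa=1$ if $\chi$ is trivial and $\kappa=0$ otherwise. If $x$ is a large
multiple of $(\log C)^{1/\delta}$, the sum for a nontrivial $\chi$ therefore
differs from the sum for the trivial one. This proves (i). For (ii), apply the
formula to the four terms of $(1-\chi_{-4})(1-\leg{\cdot}{q})$, viewed as
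characters modulo $12q$. Proper prime powers contribute only $O(\sqrt x)$.
\end{proof}

\subsection{Concluding}
Given $E$, we find a root $e\in\FF_p$ of $f$, compute $b(E)$ by
\ref{computeb}, and obtain $m!$ from Proposition~\ref{identity}. If
$p\equiv3\pmod4$ we may take $y^2=x^3+x$, and if $p\equiv2\pmod3$ we may take
$y^2=x^3+1$.

For $p\equiv1\pmod{12}$ we follow Br\"oker \cite{Bro}. Take $\ell$ as in
Lemma~\ref{small}(ii) with $q=p$. The Hilbert class polynomial of discriminant
$-\ell$ can be computed in time polynomial in $\ell$. Since $p$ is inert in
$\QQ(\sqrt{-\ell})$, its roots modulo $p$ are supersingular $j$-invariants, and
so lie in $\FF_{p^2}$. Its degree is odd, so one root lies in $\FF_p$. This
provides $E$ and proves Theorem~A${}'$. Its Corollary follows from Theorem~A.

\section{Four class numbers}
For a negative fundamental discriminant $D$ put
$\varepsilon(D)=\odd{L(0,\chi_D)}$. For $D<-4$ this is the odd part of $h(D)$
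modulo $4$.

\subsection{The Selmer module}\label{selmer}

\begin{definition} A quadruple $(D_1,\dots,D_4)$ of negative fundamental
discriminants is {\em admissible} if $D_1D_2D_3D_4$ is a square, and either all
the $D_i$ are odd or none of them is $1$ modulo $8$.
\end{definition}

Fix an admissible quadruple with distinct entries, and let $H$ be the compositum
of the fields $\QQ(\sqrt{D_i})$. It is a CM field with group
$G=\Gal(H/\QQ)\cong(\ZZ/2)^3$. The odd characters of $G$ are the
$\chi_i=\chi_{D_i}$. Let $c\in G$ be complex conjugation and put
$$R=\ZZ_2[G]/(1+c).$$
This is a local ring, and each $\chi_i$ defines a homomorphism $R\to\ZZ_2$.

Let $\Sigma$ consist of $\infty$, together with $2$ if $2$ ramifies in $H$. Let
$\Sigma'$ consist of $5$ and the odd primes that ramify in $H$. Let $\fm$ be the
product of the primes of $H$ above $\Sigma'$, and let $H_\fm^*$ be the group of
$x\in H^*$ with $\ord_w(x-1)>0$ for all $w\mid\fm$. The roots of unity in $H$
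have order dividing $24$, so $H_\fm^*$ is torsion free. Following \cite{BKS} and
\cite[\S3]{DK}, define the $G$-module
$$\Sel=\Coker\Bigl(\prod_w\ZZ\longrightarrow\Hom(H_\fm^*,\ZZ)\Bigr),\qquad
(a_w)\longmapsto\sum_wa_w\ord_w,$$
where $w$ runs over the primes of $H$ that do not lie above
$\Sigma\cup\Sigma'$. Put
$$e_i=\prod_{v\in\Sigma,\ v\ne\infty}(1-\chi_i(v))
\prod_{v\in\Sigma'}(1-\chi_i(v)v).$$
Admissibility ensures that $e_i\ne0$. We use the following case of the refined
Brumer--Stark conjecture, with base field $\QQ$ and at the prime $2$.

\begin{theorem}[{\cite[Thm.~1.2 and Rem.~1.5]{DKSW}}]\label{BS}
There is $\Theta\in R$ with $\chi_i(\Theta)=e_iL(0,\chi_i)$ for $i=1,\dots,4$,
and the zeroth Fitting ideal of $\Sel\otimes_{\ZZ[G]}R$ is $\Theta R$.
\end{theorem}

\subsection{The relation}\label{relation}

\begin{lemma}\label{unit} For $u\in R^*$ we have
$\prod_i\chi_i(u)\equiv1\pmod4$.
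\end{lemma}
\begin{proof}
Write $G=\langle c,\sigma,\tau\rangle$ and
$u=u_0+u_1\sigma+u_2\tau+u_3\sigma\tau$ with $u_j\in\ZZ_2$. The product equals
$$\bigl((u_0+u_1)^2-(u_2+u_3)^2\bigr)\bigl((u_0-u_1)^2-(u_2-u_3)^2\bigr).$$
The two factors are odd and congruent modulo $4$.
\end{proof}

Let $\nu$ be the least integer with $2^{\nu-2}\ge|D_ie_i|$ for all $i$. It is
$O(\log|D_1D_2D_3D_4|)$. Since $h(D_i)\le|D_i|$, each $\chi_i(\Theta)$ has
$2$-adic valuation at most $\nu-2$.

\begin{proposition}\label{four} Assume {\rm (Z)}. Given an admissible quadruple
and the factorizations of its entries, one can compute
$\varepsilon(D_1)\varepsilon(D_2)\varepsilon(D_3)\varepsilon(D_4)$ in polynomial
time.
\end{proposition}
\begin{proof}
If two entries coincide then so do the other two, and the product is $1$.
Suppose that they are distinct. By Proposition~\ref{computesel} we can compute
the finite $G$-module $\Sel/2^\nu$. Linear algebra then gives a presentation
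matrix of $\Sel\otimes_{\ZZ[G]}R/2^\nu$ over $R/2^\nu$, with one row for each
generator. We lift its entries to $\ZZ[G]/(1+c)$. Fitting ideals commute with
base change, so by Theorem~\ref{BS} the maximal minors generate the ideal
$(\Theta)$ of $R/2^\nu$.

Apply $\chi_1$ to the matrix and perform Gaussian elimination modulo $2^\nu$,
always choosing a pivot of least valuation. The pivots are the elementary
divisors. So the maximal minor $\theta\in R$ formed by the pivot columns is one
for which $\chi_1(\theta)$ has least valuation, and this valuation is that of
$\chi_1(\Theta)$.

Write $\theta\equiv u\Theta\pmod{2^\nu R}$. Then $\chi_1(u)$ is a unit, and so
$u\in R^*$ because $R$ is local. By the choice of $\nu$ we have
$\chi_i(\theta)/\chi_i(\Theta)\equiv\chi_i(u)\pmod4$ for each $i$.
Lemma~\ref{unit} now gives
$$\prod_i\varepsilon(D_i)=\prod_i\odd{e_i\,\chi_i(\theta)}.$$
Each $\chi_i(\theta)$ is the determinant of a known integer matrix.
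\end{proof}

\section{Proof of Theorem B${}'$}
The exponent $k$ is given by Theorem~B. The class number of an order is that of
its field times an explicit rational factor, and discriminants of bounded size
can be tabulated. So it suffices to compute $\varepsilon(D)$ for fundamental
$D$. By the Corollary to Theorem~A${}'$ we can do so when $-D$ is prime.

\subsection{The case of two primes}
A prime $q\equiv1\pmod4$ enters through the next lemma. Congruences of this kind
are due to Williams and Currie \cite{WC}. We include a proof of the one we need.

\begin{lemma}\label{two} Let $q\equiv1\pmod4$ and $\ell\equiv3\pmod4$ be primes,
with $\ell>3$ and $\leg{\ell}{q}=-1$. Put $m=(q-1)/2$. Then
$\ell^{m/2}m!\equiv\eta\pmod q$ for some $\eta\in\{\pm1\}$, and
$$\varepsilon(-\ell q)=\eta\,\odd{q+1}\,\varepsilon(-\ell).$$
\end{lemma}
\begin{proof}
Let $\chi$ and $\psi$ be the Legendre symbols modulo $q$ and $\ell$, so that
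$\chi(\ell)=\psi(q)=-1$. For $0<a<q$ put $B(a)=\sum_{0<b<a\ell/q}\psi(b)$. Then
$B(q-a)=B(a)$ and $B(a)\equiv\lfloor a\ell/q\rfloor\pmod2$.

We use Dirichlet's formula $h(D)=-\sum_{j\bmod|D|}\chi_D(j)\{j/|D|\}$ for
$D<-4$. For $D=-\ell q$ substitute $j=bq-a\ell$ with $0<a<q$ and $0<b<\ell$.
Then $\chi_D(j)=\chi(a)\psi(b)$, and $\{j/\ell q\}$ equals $b/\ell-a/q$,
increased by $1$ when $b<a\ell/q$. Hence
$h(-\ell q)=-\sum_a\chi(a)B(a)$. The formula for $D=-\ell$ gives
$$\sum_aB(a)=-\sum_b\psi(b)\lfloor bq/\ell\rfloor=(q+1)h(-\ell).$$
Let $A$ and $A'$ be the sets of residues and of nonresidues modulo $q$ in
$\{1,\dots,m\}$. Each has $m/2$ elements. Combining the two formulas, we get
\begin{equation}\label{mod8}
h(-\ell q)=(q+1)h(-\ell)-4\sum_{a\in A}B(a).
\end{equation}

For $a\in A$ write $a\ell\equiv\pm a'\pmod q$ with $a'\in A'$. The map
$a\mapsto a'$ is a bijection. If $\mu$ is the number of minus signs, then
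$$\sum_{a\in A}\lfloor a\ell/q\rfloor\equiv\sum_{a\in A}(a+a')+\mu
\equiv\frac m2+\mu\pmod2.$$
Let $\Pi$ be the product of the elements of $A$. Multiplying the congruences
$a\ell\equiv\pm a'$ gives $\ell^{m/2}\Pi^2\equiv(-1)^\mu m!\pmod q$. The product
of all residues modulo $q$ is $-1$, so $\Pi^2\equiv-(-1)^{m/2}$. Also
$m!^2\equiv-1$. Therefore $(-1)^{m/2+\mu}\equiv\ell^{m/2}m!\pmod q$, and the sum
in \eqref{mod8} is even exactly when $\eta=1$. Since
$(q+1)h(-\ell)\equiv2\pmod4$, the lemma follows.
\end{proof}

Given $q$, we take $\ell$ from Lemma~\ref{small}(ii). Theorem~A${}'$ computes
$\eta$, and so $\varepsilon(-\ell q)$ is computed in polynomial time.

\subsection{The odd case}
An odd $D$ is a product of prime discriminants, an odd number of which are
negative. Write $D=d_0f_1\cdots f_s$, where $d_0$ is a negative prime
discriminant and each $f_j$ is either a prime $q\equiv1\pmod4$ or a product
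$dd'$ of two negative prime discriminants. We compute $\varepsilon(d_0f_j)$ by
applying Proposition~\ref{four} to
$$(d_0q,\ d_0,\ -\ell q,\ -\ell)\qquad\hbox{or}\qquad(d_0dd',\ d_0,\ d,\ d')$$
respectively. Then, for $j=2,\dots,s$, we apply it to
$$(d_0f_1\cdots f_j,\ \ d_0f_1\cdots f_{j-1},\ \ d_0f_j,\ \ d_0).$$
All these quadruples have odd entries and are admissible. In each of them
$\varepsilon$ is already known on the last three entries. After $O(\log|D|)$
steps we obtain $\varepsilon(D)$.

\subsection{The general case}
Let $D$ be even. The discriminants $-4,-8,-20,-24,-40,-56$ represent the six
ramified quadratic extensions of $\QQ_2$. Choose $D_0$ among them so that $DD_0$
is a square in $\QQ_2$, and let $D'$ be the discriminant of
$\QQ(\sqrt{-3DD_0})$. Then $D'<0$ and $D'\equiv5\pmod8$. Hence
$(D,D_0,D',-3)$ is admissible. We know $\varepsilon(D')$ by the odd case, so
Proposition~\ref{four} gives $\varepsilon(D)$. This proves Theorem~B${}'$.

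\appendix
\section{Appendix}
We keep the notation of \ref{selmer} and \ref{relation}, assume (Z), and compute
$\Sel/2^\nu$. Polynomial time now refers to $\log|D_1D_2D_3D_4|$. We need units
only modulo powers of the form $x^{2^n}$ with $x\in H^*$. For the quadratic
subfields we use Gauss's extraction of square roots of ideal classes, as in
\cite{Lag,BS}. We then pass to $H$ by a norm relation and square roots, as is
done for multiquadratic fields in \cite{BBVLV}.

\subsection{Units modulo powers of two}\label{setup}
By Lemma~\ref{small}(i) we can choose a set $S$, consisting of $2$, of
$\Sigma\cup\Sigma'$ and of all primes up to a polynomial bound, with the
following properties. Put $S_0=S\setminus\Sigma'$.
\begin{itemize}
\item[a)] For each quadratic field $K\subset H$, the primes above $S$ generate a
subgroup of odd index in the narrow class group of $K$.
\item[b)] The primes above $S_0$ generate a subgroup of odd index in the ray
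class group of $H$ modulo $\fm$.
\end{itemize}
For $F$ equal to $\QQ$, to a quadratic subfield or to $H$, put
$$V_n(F)=\{x\in F^*:\ \ord_wx\equiv0\ ({\rm mod}\ 2^n)
\hbox{ for all $w$ not above $S$}\}/F^{*2^n}.$$
The $S$-class number of $F$ is odd, so
$V_n(F)=\cO_{F,S}^*/\cO_{F,S}^{*2^n}$. In particular, elements of $V_n(F)$
generate it as soon as their images generate $V_1(F)$. Below, $n$ is always
polynomially bounded.

We store elements of $F^*$ as unexpanded products $\prod y_j^{a_j}$. Valuations,
local square classes, residues and Galois conjugates are computed factor by
factor. To take the square root of such a product that is known to be a square,
we reduce the exponents modulo $2$ and extract the square root of the expanded
remainder.

\subsection{The quadratic subfields}
We use the following result of Simon \cite{Sim}: given an isotropic integral
ternary quadratic form and the factorization of its determinant, one can find a
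nontrivial zero in polynomial time.

\begin{lemma}\label{quad} For a quadratic field $K\subset H$, generators of
$V_n(K)$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
A fractional ideal $\fc$ of norm $1$ can be written as
\begin{equation}\label{h90}
\fc=\fb/\bar\fb=\fb^2/\Nm\fb,\qquad\fb=\fc\cap\cO_K,
\end{equation}
and this requires no factoring. Write $\fa\sim\fa'$ if two ideals agree outside
$S$.

Let $n=1$. By Hasse's norm theorem, Hilbert symbols determine the subgroup of
$V_1(\QQ)$ consisting of norms from $K$. For each squarefree integer $a$ in a
basis of this subgroup we solve $\Nm x=a$. The part of $(x)$ prime to $S$ has
norm $1$, so \eqref{h90} gives $\fb$ with $(x\,\Nm\fb)\sim\fb^2$. The elements
$x\,\Nm\fb$, together with $-1$ and the primes in $S$, generate $V_1(K)$.
Indeed, modulo the former, any element of $V_1(K)$ has square norm. By Hilbert's
Theorem~90 it is then a rational number times a square. This rational number
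lies in $V_1(\QQ)$, because the primes outside $S$ are unramified.

It remains to lift a generator from $V_j(K)$ to $V_{j+1}(K)$. Suppose that we
know $x$ and $\fa$ with $(x)\sim\fa^{2^j}$. By reducing $\fa$, and changing $x$
by a $2^j$-th power, we may assume that $\fa$ is integral of norm at most
$\sqrt{|d_K|}$. By a), and linear algebra on genus characters, we can multiply
$\fa$ by distinct primes above $S$ so that it lies in the principal genus. The
ternary form
$$\Nm(y)/\Nm\fa-z^2\qquad(y\in\fa,\ z\in\ZZ)$$
is then isotropic. Its determinant is $d_K$ up to sign and a power of $2$, so we
can find a zero, and necessarily $yz\neq0$. Applying \eqref{h90} to $(z/y)\fa$
gives $\fa=(y')\fb^2$ with $y'=y/(z\,\Nm\fb)$. The element
$x'=x\cdot(y')^{-2^j}$ satisfies $(x')\sim\fb^{2^{j+1}}$ and lifts $x$. Since
the ideal is reduced at each step, the new factors have polynomial size,
independently of $j$.
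\end{proof}

\subsection{Passing to $H$}

\begin{lemma}\label{big} One can compute in polynomial time a decomposition of
$V_n(H)$ into cyclic groups, with generators, and the action of $G$ on it.
\end{lemma}
\begin{proof}
The map from $V_1(H)$ to the product of the groups $H_w^*/H_w^{*2}$, for $w$
above $S$, is injective. For if $x$ is in the kernel, then $H(\sqrt x)/H$ is
unramified and split above $S$, and so is trivial by b). Thus we can find all
relations modulo squares among given elements of $V_1(H)$.

The norms to the seven quadratic subfields satisfy
$$u^4=\Nm_{H/\QQ}(u)^{-3}\prod_K\Nm_{H/K}(u).$$
So Lemma~\ref{quad} gives generators of a subgroup of $V_{n+2}(H)$ that contains
all fourth powers.

Suppose that $x_1,\dots,x_s$ generate a subgroup of $V_j(H)$ that contains all
$2^a$-th powers, where $a\ge1$ and $j\ge2$. Compute a basis of the lattice of
$(b_i)\in\ZZ^s$ for which $\prod x_i^{b_i}$ is a square, and take the square
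roots of the corresponding products. Together with $-1$ they generate a subgroup
of $V_{j-1}(H)$ that contains all $2^{a-1}$-th powers. To see this, write
$u^{2^a}=z^{2^j}\prod x_i^{b_i}$ for an $S$-unit $u$, and take square roots.
Two such steps give generators of $V_n(H)$.

Let $\zeta$ generate the roots of unity of $2$-power order in $H$. Choose among
our generators $u_1,\dots,u_t$ that form, with $\zeta$, a basis of $V_1(H)$.
Then $V_n(H)$ is the direct sum of the image of $\langle\zeta\rangle$ and of the
free $\ZZ/2^n$-module on the $u_i$.

To find the action of $G$ we must express a given $x_0\in V_n(H)$ in this basis.
For $j=0,\dots,n-1$ find a product $\beta_j$ of distinct basis elements such
that $x_j/\beta_j$ is a square, and let $x_{j+1}$ be its square root. Then
$x_0=x_n^{2^n}\prod_j\beta_j^{2^j}$.

The sizes stay polynomial. Let $y_1,y_2,\dots$ be the factors that occur in
$x_0$ and in the basis, and let $Y$ be the sum of their logarithmic heights.
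Each $x_j$ is a power product of the $y_i$ times a single element $z_j$, where
$z_0=1$ and $z_{j+1}^2$ is $z_j$ times a product of distinct $y_i$. By
induction, $z_j$ has logarithmic height at most $Y$.
\end{proof}

\subsection{Computing the Selmer module}

\begin{proposition}\label{computesel} The $G$-module $\Sel/2^\nu$ can be
computed in polynomial time.
\end{proposition}
\begin{proof}
Let $U=\cO_{H,S_0}^*\cap H_\fm^*$, a free abelian group of finite rank. By b),
the valuations identify $H_\fm^*/U$ with a subgroup of odd index in the free
abelian group on the primes not above $S$. Restriction of homomorphisms to $U$
therefore maps $\Sel$, with kernel of odd order, onto the quotient of
$\Hom(U,\ZZ)$ by the $\ord_w$ with $w$ above $S_0\setminus\Sigma$. Hence
$$\Sel/2^\nu\cong\Hom(U/U^{2^\nu},\ZZ/2^\nu)\big/
\bigl(\ord_w:\ w\hbox{ above }S_0\setminus\Sigma\bigr).$$
So it suffices to compute $U/U^{2^\nu}$, with its $G$-action and valuations.

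Put $A=\prod_{w\mid\fm}H_w^*/(1+\fm_w)$, where $\fm_w$ is the maximal ideal at
$w$. Each factor is $\ZZ$ times the multiplicative group of a finite field. The
map $\cO_{H,S}^*\to A$ has kernel $U$, and by b) its cokernel has odd order. Let
$2^a$ be the exponent of the $2$-primary torsion of $A$, and take $n=\nu+a$. The
image of $U$ in $V_n(H)$ is then
$$\overline U=\Ker\bigl(V_n(H)\longrightarrow A/A^{2^n}\bigr).$$
This kernel can be computed from Lemma~\ref{big}, since discrete logarithms in a
cyclic $2$-group take polynomial time.

Finally, suppose that $u\in U$ equals $v^{2^n}$ for an $S$-unit $v$. The image
of $v$ in $A$ is then $2$-primary torsion, so $v^{2^a}\in U$ and
$u\in U^{2^\nu}$. Hence $U/U^{2^\nu}=\overline U/\overline U^{\,2^\nu}$.
\end{proof}

\end{document}
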